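\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem*{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

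\title{Spherical Subgroup Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ }
The spherical subgroup schemes of a reductive group over an algebraically closed field of characteristic $p>7$ are classified by combinatorial data. They are not assumed to be reduced or connected. Together with the theory of embeddings this classifies all spherical varieties in these characteristics. The Witt algebra is used to show that the classification fails for $p=5$ and $p=7$.

\section*{Introduction}

Let $G$ be a reductive group over an algebraically closed field. A subgroup scheme $H$ of $G$ is \emph{spherical} if a Borel subgroup has an open orbit in $G/H$. The embeddings of a given $G/H$ are described by colored fans in every characteristic (\cite{Kn1}), and Wedhorn \cite{Wed} has extended this description to arbitrary base fields. In characteristic $0$ the subgroups $H$ are classified in terms of Luna's spherical systems (\cite{Lu}, \cite{Lo}, \cite{BP}, \cite{CF}). In positive characteristic this problem is recorded as open in \cite{Wed}. Two new phenomena occur there. The group $H$ can be twisted by Frobenius, even by different powers along different roots of one simple factor. And $H$ need not be reduced. Our main result accounts for both (Theorem~\ref{Main}, Corollary~\ref{Steinberg} and Proposition~\ref{Witt}).

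\begin{introtheorem}
Let the characteristic be $p>7$.
\begin{enumerate}
\item[(1)] The conjugacy classes of spherical subgroup schemes of $G$ correspond bijectively to the isomorphism classes of spherical data for $G$ (Definition~\ref{Datum}).
\item[(2)] Every class has a representative defined over $\mathbb{F}_p$. The equations of its colors arise from equations of colors for a power of $G$ in characteristic $0$, by reducing modulo $p$ and substituting $(g,Fg,\dots,F^ng)$.
\end{enumerate}
Assertion (1) fails for $p=5$ in type $B_2$ and for $p=7$ in type $G_2$.
\end{introtheorem}

A spherical datum has three parts. The first is a spherical system on infinitely many copies of the Dynkin diagram, on which the Frobenius $F$ acts as a shift. The second is a \emph{cut}, that is, a choice of one color in each $F$-orbit. It records the infinitesimal structure of the colors. The third is a lattice, as in Luna's theory. The central point is Theorem~\ref{Exact}: a cut comes from a subgroup scheme if and only if the colors below it form a distinguished set. This supplies the conditions special to positive characteristic that Knop left open when he proposed $p$-spherical systems in \cite{Kn4}.

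Several classes of spherical subgroups were known. Among reduced groups these are the subgroups of corank one (Knop \cite{Kn5}) and the connected reductive ones (Knop and R\"ohrle \cite{KR1}, \cite{KR2}). Non-reduced groups were classified if $G$ has rank one (Knop \cite{Kn3}), if $H$ is parabolic (Wenzel \cite{Wen}), and if $H$ is horospherical (Maccan and Terpereau \cite{MT}). These results also cover smaller primes. We use the classification in characteristic $0$ and results from \cite{Kn4}, \cite{Kn5}, \cite{Wen} and \cite{MT}. What is needed is stated in the appendix.

Several of the methods are adapted from other sources. The slices of Section~\ref{SLICE} are a variant of the local structure theorem of \cite{BLV}. The study of their terms of lowest order follows Alexeev and Brion \cite{AB} and Avdeev and Cupit-Foutou \cite{ACF}. The passage to a power of $G$ is analogous to Steinberg's tensor product theorem. Section~\ref{UNIQUE} uses Tits' amalgam argument \cite{Ti2} in the way it is used in Phan theory (see \cite{DM}), and it imitates his rigidity theorem \cite[4.1.1]{Ti1}.

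\tableofcontents

\bigskip
\noindent\textbf{Notation}

\smallskip
\noindent\textit{Groups}.
Except in Section~\ref{SMALL}, $k$ is algebraically closed of characteristic $p>7$. Subgroups, stabilizers and intersections are scheme-theoretic. We fix a split form of $G$ over $\ZZ$, a Borel subgroup $B=TU$, and the opposite unipotent group $U^-$. The Frobenius endomorphism is $F$. In Sections~\ref{EQ} to~\ref{CLOSED} the group $G$ is semisimple and simply connected.

\smallskip
\noindent\textit{Roots}.
The set of simple roots is $S$, and $\omega_\alpha$ is the fundamental weight of $\alpha\in S$. For $J\subseteq S$ we have the parabolic subgroup $P_J\supseteq B$, its Levi subgroup $L_J$, and the derived group $G_J$ of $L_J$. A root $\mu$ has a root vector $e_\mu$ and a root group $U_\mu$, with Frobenius kernels $U_{\mu,m}$. We put $U_{\mu,\infty}=U_\mu$. A dominant weight $\lambda$ is \emph{restricted} if $\pair{\lambda}{\alpha}<p$ for all $\alpha\in S$. The labels (A1) to (A6) refer to the appendix.

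%------------------------------------------------------------------
\section{Spherical data}

Let $\tilde S=\ZZ\times S$, considered as a disjoint union of Dynkin diagrams. We write $F^i\alpha$ for $(i,\alpha)$ and call $i$ its \emph{level}. The definition of a spherical system in the appendix makes sense for $\tilde S$.

\begin{definition}
A \emph{periodic system} is a spherical system $(\tilde S^p,\tilde\Sigma,\tilde\Delta,c)$ for $\tilde S$ with an automorphism $F$ that induces the shift on $\tilde S$, such that no color is moved by two roots in the same $F$-orbit.

A \emph{cut} is a set $\Delta$ of representatives of the $F$-orbits in $\tilde\Delta$ whose elements are moved only by roots of level $\ge0$. The color $F^iD$ with $D\in\Delta$ is \emph{present} if $i\ge0$ and \emph{absent} if $i<0$. Set
\begin{align*}
C&=\{\gamma\in\NN\tilde\Sigma \;;\; c(E,\gamma)\le0\text{ for all absent }E\},\\
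C_0&=\{\gamma\in\NN\tilde\Sigma \;;\; c(E,\gamma)=0\text{ for all absent }E\}.
\end{align*}
The cut is \emph{distinguished} if $C=C_0$.
\end{definition}

For $\gamma\in\ZZ\tilde S$ let $\bar\gamma\in\ZZ[1/p]S$ be obtained by substituting $p$ for $F$. Let $\Sigma$ be the family of the $\bar\sigma$, where $\sigma\in\tilde\Sigma$ has lowest level $0$. For $D\in\Delta$ let $\omega_{D,i}$ be the part of level $i$ of the weight of $D$. Put
\[
\omega_D=\sum_ip^i\omega_{D,i},\qquad \delta_D(\bar\gamma)=\sum_ip^ic(F^iD,\gamma)\quad(\gamma\in\ZZ\tilde\Sigma).
\]
Then $\bar\gamma=\sum_D\delta_D(\bar\gamma)\omega_D$. We call $((\omega_D),\Sigma,(\delta_D))$ the \emph{fold}. An ordinary spherical system is the fold of the periodic system that repeats it on every level.

\begin{lemma}\label{FoldInj}
The family $\Sigma$ is linearly independent, so $\delta_D$ is a well-defined linear form on $\QQ\Sigma$. The fold determines the periodic system and the cut.
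\end{lemma}

\begin{proof}
Take an invariant scalar product on $\QQ S$, and use $p^{2i}$ times this product on level $i$. Then $(\bar\sigma,\bar\tau)=\sum_dp^{-d}(\sigma,F^d\tau)$. If $\sigma,\tau\in\tilde\Sigma$ lie in different $F$-orbits, every term is $\le0$, by (A1) and (A4) applied to finite localizations. Pairwise obtuse vectors in an open half-space are linearly independent.

The $\omega_D$ determine which roots move which colors, and $\Sigma$ determines $\tilde\Sigma$. By the list in the appendix all $c(E,\sigma)$ lie in $[-6,2]$. A Laurent polynomial with integer coefficients in this range is determined by its value at $p$.
\end{proof}

Let $G'$ be the simply connected cover of the derived group of $G$, and let $Z$ be the maximal central torus of $G$. The weights $\omega_D$ define a homomorphism $\omega$ from $\ZZ^\Delta\oplus X^*(Z)$ to the weight lattice of $G'\times Z$. This lattice contains $X^*(T)$. For a distinguished cut let
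\[
\Xi\subseteq\ZZ^\Delta
\]
be the subgroup generated by the vectors $(\delta_D(\bar\gamma))_D$ with $\gamma\in C_0$.

\begin{definition}\label{Datum}
A \emph{spherical datum} for $G$ consists of a periodic system, a distinguished cut $\Delta$, and a subgroup $\Lambda$ with $\Xi\subseteq\Lambda\subseteq\ZZ^\Delta\oplus X^*(Z)$, subject to the following conditions.
\begin{enumerate}
\item[(a)] The map $\omega$ embeds $\Lambda$ into $X^*(T)$.
\item[(b)] If $\alpha\in S$ and $2\alpha\in\Sigma$, then $\alpha\notin\omega(\Lambda)[1/p]$.
\end{enumerate}
An isomorphism is a bijection of the colors that preserves all the data.
\end{definition}

\begin{remark}
If $\Sigma=\emptyset$, a datum consists of integers $m(\alpha)\ge0$ for $\alpha\notin S^p$ and a lattice of weights on which $\alpha^\vee$ is divisible by $p^{m(\alpha)}$ for $\alpha\notin S^p$ and is zero for $\alpha\in S^p$. This is the case treated in \cite{MT}.

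Being distinguished is stronger than a bound on denominators. For $G=\mathrm{SL}_2^3$ repeat on every level the system with $\Sigma=S$ in which $\alpha_i$ moves $D$ and $E_i$. For the cut $\{D,FE_1,FE_2,FE_3\}$ all forms $\delta$ are integral on $p\ZZ\Sigma$. But the $E_i$ take the values $0,0,-2$ on $\alpha_1+\alpha_2$, so this cut is not distinguished.
\end{remark}

%------------------------------------------------------------------
\section{Equations of colors}\label{EQ}

For a dominant weight $\lambda$ let $V(\lambda)$ be the space of $f\in\mathcal O(G)$ with $f(b^{-1}g)=\lambda(b)f(g)$ for $b\in B$. The group $G$ acts by right translation. A vector of weight $-\lambda+\gamma$ is said to have \emph{degree} $\gamma\in\NN S$. Degree $0$ is spanned by a $U^-$-invariant vector $o_\lambda$ with $o_\lambda(1)=1$. Restriction to $G_J$ is the projection to the degrees in $\NN J$ (\cite[II.5.21]{Ja}).

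If $\lambda$ is restricted, then
\begin{equation}\label{Socle}
\text{a vector of $V(\lambda)$ killed by $e_{-\alpha}$ for all $\alpha\in S$ lies in $ko_\lambda$.}
\end{equation}
Indeed, multiplication by $o_{(p-1)\rho-\lambda}$ embeds $V(\lambda)$ into the Steinberg module, which is free of rank one over the restricted enveloping algebra of $\Lie U^-$.

Let $(\omega_D)_{D\in\Delta}$ be a finite family of non-zero dominant weights. We say that $\alpha\in S$ \emph{moves} $D$ if $\pair{\omega_D}{\alpha}\ne0$. A simple root is \emph{white} if it moves some $D$, and \emph{black} otherwise. A \emph{tuple} is a family $x=(x_D)$ with $x_D\in V(\omega_D)$ and $x_D(1)=1$. The tuples form a $B$-stable open affine space
\[
\Aff\subseteq\PP=\prod_D\PP(V(\omega_D)),
\]
which $T$ contracts to $o=(o_{\omega_D})$. The only closed $G$-orbit in $\PP$ is $Go$. We write $G_x$ for the stabilizer of $x\in\PP$, and $x_\gamma$ for the component of degree $\gamma$. Set
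\[
\Gamma(x)=\{\gamma\ne0\;;\;x_\gamma\ne0\}.
\]
The restrictions to $G_J$ of the $x_D$ moved by $J$ form a tuple $x|J$.

Let $H$ be spherical with $BH$ open. The line bundle of a color $D$ of $G/H$ is $G$-linearizable. Its canonical section is therefore a $B\times H$-eigenfunction $x_D$ on $G$, the \emph{equation} of $D$. All $B\times H$-eigenfunctions are monomials in the equations. So $H\subseteq G_x$, and both groups have the same equations. We call $H$ \emph{spherically closed} if $H=G_x$.

\begin{definition}
A tuple $x$ is \emph{admissible} if $Gx\cap\Aff=Bx$. Then $G_x$ is spherical, the $x_D$ are monomials in its equations, and every equation occurs. An admissible tuple is \emph{spherical} if $\Delta$ can be identified with the set of colors of $G/G_x$ in such a way that each $x_D$ is the equation of $D$ raised to a power of $p$. It is \emph{exact} if all these exponents are $1$.
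\end{definition}

Thus exact tuples correspond to spherically closed subgroups.

For admissible $x$ let $\Lambda(x)$ be the weight lattice of $G/G_x$, and let $\Sigma$ be its set of spherical roots, normalized as in (A4). For $\gamma\in\Lambda(x)$ let $\varphi_\gamma$ be the rational function on $Gx$ with $\varphi_\gamma(bx)=\gamma(b)$ for $b\in B$. If $x$ is spherical, there are unique $\delta_D(\gamma)\in\ZZ[1/p]$ with
\[
\varphi_\gamma(gx)=\prod_Dx_D(g)^{-\delta_D(\gamma)}.
\]
We call $((\omega_D),\Sigma,(\delta_D))$ the \emph{invariants} of $x$. If $\alpha$ moves $D$, then $x_D|G_\alpha$ is a binary form. It has two zeros if $\alpha$ is of type $2a$ and one zero otherwise. Their multiplicity is a power $q_{D,\alpha}$ of $p$. The relations (A3) hold for spherical tuples.

\begin{lemma}\label{Roots}
If $x$ is spherical and $p$ divides $\omega_D$, then $x_D$ is a $p$-th power.
\end{lemma}

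\begin{proof}
For $g\in BG_x(k)$ the function $s\mapsto x_D(sg)$ on $G_\alpha$ is a multiple of a translate of $x_D|G_\alpha$. Hence it is a $p$-th power. The Lie algebras of the $G_\alpha$ generate $\Lie G$, so $dx_D=0$.
\end{proof}

By \emph{extracting roots} we can therefore pass to a spherical tuple with $\min_\alpha q_{D,\alpha}=1$ for all $D$. This changes neither $\Sigma$ nor the forms $q_{D,\alpha}\delta_D$.

%------------------------------------------------------------------
\section{Slices}\label{SLICE}

Let $N$ be the unipotent radical of the parabolic subgroup given by the black roots. Let $p^{m(\alpha)}$ be the largest power of $p$ that divides all $\pair{\omega_D}{\alpha}$, with $m(\alpha)=\infty$ for black $\alpha$. For a positive root $\mu$ let $m(\mu)$ be the minimum of $m$ on $\supp\mu$. By (A6) we have $G_o\cap U_\mu=U_{\mu,m(\mu)}$.

We identify $T_o\PP$ with the part of non-zero degree of $\bigoplus V(\omega_D)$. The tangent space $\Tc$ of $Go$ at $o$ has a basis of vectors $v_\mu$ of degree $p^{m(\mu)}\mu$, where $\mu$ runs through the roots of $N$. Choose homogeneous linear forms $\ell_\mu$ with $\ell_\mu(v_\mu)\ne0$. Their common zero set $W\subseteq\Aff$ is called a \emph{slice}.

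The weights are \emph{separable} if $m(\alpha)=0$ for all white $\alpha$. Then $v_\mu=e_\mu o$. Restricted weights are separable. The next three lemmas and formula \eqref{M} also hold in characteristic $0$, where all weights count as restricted.

\begin{lemma}\label{SliceLem}
The action map $N\times W\to\Aff$ is finite and surjective. For separable weights it is an isomorphism.
\end{lemma}

\begin{proof}
This is a $T$-equivariant map between contracted affine spaces of the same dimension. The scheme $No\cap W$ is contracted to $o$ and has no tangent vector there. So the fiber over $o$ has only one point, and the map is finite. For separable weights its linear part is invertible.
\end{proof}

In the separable case let $\pr\colon\Aff\to W$ be the resulting projection.

\begin{lemma}\label{Cone}
Let $x\in W$ be admissible.
\begin{enumerate}
\item[(1)] One has $\QQ_{\ge0}\Gamma(x)=\QQ_{\ge0}\Sigma$ and $\Lambda(x)\subseteq\ZZ\Gamma(x)$.
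\item[(2)] For separable weights, $\Lambda(x)=\ZZ\Gamma(x)$.
\item[(3)] Suppose in addition that $x$ is spherical and that the $\ell_\mu$ involve only the components in $\Delta_0\subseteq\Delta$. If the degree $\gamma$ occurs in $x_D$ for some $D\in\Delta_0$, then $\delta_E(\gamma)\le0$ for all $E\notin\Delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $T\cap G_x$ is the common kernel of $\Gamma(x)$, so $\Lambda(x)\subseteq\ZZ\Gamma(x)$. Let $Y$ be the closure of $Gx$. As $Bx=NTx$ by (A3), the map $N\times\overline{Tx}\to Y\cap\Aff$ is finite and surjective. Hence the two lattices have the same rank, and $\varphi_\gamma$ is integral over $\mathcal O(Y\cap\Aff)$ if and only if $\gamma\in\QQ_{\ge0}\Gamma(x)$.

The center on $Y$ of any $G$-invariant valuation contains $o$. Moreover, every $B$-stable prime divisor of the normalization of $Y$ that meets the preimage of $\Aff$ is $G$-stable. So $\varphi_\gamma$ is integral if and only if all invariant valuations are $\ge0$ on it. This means $\gamma\in\QQ_{\ge0}\Sigma$ and proves (1).

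In the separable case $\pr(ntx)=tx$. So $\varphi_\gamma$ is a coordinate of $\pr$ for every $\gamma\in\Gamma(x)$, which proves (2). In (3) this coordinate depends only on the components in $\Delta_0$. Hence it has no pole along $E$.
\end{proof}

\begin{lemma}\label{Local}
If $x$ is spherical, then so is $x|J$. Its spherical roots are those in $\Sigma\cap\ZZ J$, and its forms $\delta_D$ are obtained by restriction.
\end{lemma}

\begin{proof}
Let $H^J$ be the image of $G_x\cap P_J$ in $L_J$. The colors of $L_J/H^J$ correspond to the $B$-orbits of codimension one in $P_Jx$, hence to the colors moved by $J$. They are the zero sets of the components of $x|J$, and $H^J$ fixes $x|J$. The multiplicities can be read off on the groups $G_\alpha$, so they are powers of $p$. Thus $x|J$ is spherical.

By Lemma~\ref{SliceLem} we may assume that $x$ lies in a slice. Then so does $x|J$, and $\Gamma(x|J)=\Gamma(x)\cap\NN J$. Now Lemma~\ref{Cone} gives the spherical roots. The last assertion holds because an eigenfunction on $L_J/H^J$ is determined by its weight.
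\end{proof}

For the rest of this section let the weights be restricted. Let $\delta_D$ be integral linear forms on some lattice of weights, with $\sum_D\delta_D(\gamma)\omega_D=\gamma$. For $y\in W$ with $\Gamma(y)$ in this lattice consider the condition
\begin{equation}\label{M}
\pr(gy)=\sum_\gamma\Big(\prod_Dy_D(g)^{-\delta_D(\gamma)}\Big)y_\gamma\qquad\text{whenever } gy\in\Aff.
\end{equation}
It holds for every spherical tuple in $W$, and it implies that $y$ is admissible. It is closed and $T$-stable. Suppose that $y$ satisfies it and that $\sigma$ spans an extremal ray of $\QQ_{\ge0}\Gamma(y)$. Then
\[
y^\sigma=\sum_{\gamma\in\QQ\sigma}y_\gamma
\]
lies in $\overline{Ty}$ and satisfies \eqref{M} as well.

We call a homogeneous vector $v\in T_o\PP\setminus\Tc$ \emph{primitive} if it is $U^-$-invariant modulo $\Tc$.

\begin{lemma}\label{First}
Let $y\ne y'$ satisfy \eqref{M} with the same forms $\delta_D$. If $\gamma$ has minimal height with $y_\gamma\ne y'_\gamma$, then $y'_\gamma-y_\gamma$ is primitive.
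\end{lemma}

\begin{proof}
Put $h=\hgt\gamma$, and let $v$ be the part of $y'-y$ of height $h$. Apply \eqref{M} with $g=u\in U^-$ to $\sum s^{\hgt\nu}y_\nu$ and to $\sum s^{\hgt\nu}y'_\nu$, and subtract. As $o_{\omega_D}(u)=1$, the coefficient of $s^h$ gives $d\pr_o(uv)=v$. So $v$ is $U^-$-invariant modulo $\Tc$, and so are its homogeneous components. They are tangent to $W$.
\end{proof}

\begin{lemma}\label{Prim}
Let $v$ be primitive of degree $\gamma$.
\begin{enumerate}
\item[(1)] One has $\gamma=\eta+\mu$ with $\eta\in S$, where either $\mu=0$, or $\mu$ is a root of $N$ and $e_{-\eta}v\in k^\times e_\mu o$. In particular all coefficients of $\gamma$ are $\le7$.
\item[(2)] Let $\alpha\in S$ with $\pair{\gamma}{\alpha}>0$. After changing $v$ by an element of $\Tc$, one has $v_D=0$ for every $D$ not moved by $\alpha$. Then no root in $\supp\mu$ moves such a $D$.
\end{enumerate}
\end{lemma}

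\begin{proof}
Assertion (1) follows from \eqref{Socle}. For (2), project to the factors not moved by $\alpha$. There $G_\alpha$ fixes $o$ and acts on $T_o\PP/\Tc$. The image of $v$ is $U_{-\alpha}$-invariant and has positive weight, so it is zero. This gives the first claim. It implies $e_\mu o_{\omega_D}=0$, and then $\omega_D$ is orthogonal to $\supp\mu$ by (A6).
\end{proof}

Comparing $y^\sigma$ with $o$ we obtain:

\begin{corollary}\label{Small}
If $y$ satisfies \eqref{M}, then every extremal ray of $\QQ_{\ge0}\Gamma(y)$ contains an element of $\Gamma(y)$ whose coefficients are $\le7$.
\end{corollary}

%------------------------------------------------------------------
\section{Reduction modulo $p$}

The following criterion will be used twice.

\begin{lemma}\label{Recog}
Let $((\omega_D),\Sigma,(\delta_D))$ be a fold. Let $x$ be an admissible tuple with these weights that lies in a slice. Assume the following.
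\begin{enumerate}
\item[(a)] $\Gamma(x)\subseteq\ZZ[1/p]\Sigma$ and $\QQ_{\ge0}\Gamma(x)=\QQ_{\ge0}\Sigma$.
\item[(b)] $\prod_Dx_D(h)^{\delta_D(\gamma)}=1$ for $h\in G_x(k)$ and $\gamma\in\Gamma(x)$.
\item[(c)] For $\alpha\in S\cap\Sigma$ every $x_D|G_\alpha$ is a power of a linear form.
\end{enumerate}
Then $x$ is spherical, and its invariants are the given fold.
\end{lemma}

\begin{proof}
By Lemma~\ref{Cone} the spherical roots of $x$ span the same rays as $\Sigma$. If $\alpha\in\Sigma$, then some $\pair{\omega_D}{\alpha}$ is odd, so $\alpha$ is not of type $2a$ for $G_x$. If $2\alpha\in\Sigma$, then $\alpha\notin\Lambda(x)[1/p]$ by (a), so $\alpha$ is not of type $a$. Hence the spherical roots and the types are the prescribed ones.

Every color of $G/G_x$ occurs in some $x_D$. By (c) it occurs in only one, and for each $\alpha$ moving $D$ exactly one color moved by $\alpha$ occurs in $x_D$. We claim that this color is the same for two roots $\alpha,\beta$ that move $D$. In type $b$ this is part of (A3). In type $a$ let $E$ be the color for $\alpha$, and let $n$ be its multiplicity in $x_D$. By (b) we have $\delta_E(\beta)=n\delta_D(\beta)>0$, so $\beta$ moves $E$ by (A3).

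Thus $x_D$ is a power of a single equation. Comparing weights shows that the exponent is a power of $p$. Finally (b) identifies the forms $\delta_D$.
\end{proof}

Now take an ordinary spherical system. Its weights are restricted. Choose forms $\ell_\mu$ over $\ZZ$ with $\ell_\mu(e_\mu o)$ prime to $p$. Then $N\times W\to\Aff$ is an isomorphism over $\ZZ_{(p)}$, so \eqref{M} is preserved by reduction modulo $p$.

\begin{proposition}\label{Reduction}
There is a tuple $x\in W(\overline\ZZ_p)$ such that $x$ and its reduction $y$ are both spherical with the given invariants. It is unique up to elements $t\in T$ for which all $\sigma(t)$, $\sigma\in\Sigma$, are units. For each $\sigma\in\Sigma$ the set $\Gamma(y)\cap\QQ\sigma$ generates $\ZZ\sigma$.
\end{proposition}

\begin{proof}
By (A1) the tuples in $W(\overline\QQ_p)$ with the given invariants form one $T$-orbit. Let $x$ be one of them. By Lemma~\ref{Cone}, $\Gamma(x)$ lies in $\NN\Sigma$ and spans $\QQ_{\ge0}\Sigma$. The tuple $tx$ is integral if and only if the valuation of $t$ lies in
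\[
\Pi=\{v\in\operatorname{Hom}(\ZZ\Sigma,\QQ)\;;\;v(\gamma)+\operatorname{val}(x_\gamma)\ge0\text{ for all }\gamma\in\Gamma(x)\}.
\]
This polyhedron has full dimension and contains no line. At a vertex, the reduction $y$ of $tx$ satisfies \eqref{M}, and $\Gamma(y)$ spans the normal cone. By Lemma~\ref{Cone} and (A4), this cone is simplicial and has pairwise obtuse generators.

Suppose that $\Pi$ has a bounded edge. Let $\Sigma_0\cup\{\tau\}$ and $\Sigma_0\cup\{\tau'\}$ generate the normal cones at its ends. The orthogonal projections of $\tau$ and $\tau'$ to $\Sigma_0^\perp$ are non-zero and point in opposite directions. By obtuseness they arise by adding elements of $\QQ_{\ge0}\Sigma_0$. So both lie in the strictly convex cone $\QQ_{\ge0}\Sigma$, a contradiction.

Hence $\Pi$ has only one vertex, and its normal cone is $\QQ_{\ge0}\Sigma$. Lemma~\ref{Recog} applies to the corresponding reduction $y$, where (b) follows from \eqref{M}. This proves existence and uniqueness.

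Let $\Gamma(y)\cap\QQ\sigma$ generate $d\ZZ\sigma$. This is the lattice $\Lambda(y^\sigma)$. The first paragraph of the proof of Lemma~\ref{Recog} shows that $\sigma$ is the spherical root of $y^\sigma$. So $d$ is a power of $p$ by (A4), and $d\le7$ by Corollary~\ref{Small}.
\end{proof}

%------------------------------------------------------------------
\section{Folding and unfolding}\label{FOLD}

Fix a periodic system with a cut, not necessarily distinguished. For finite $K\subseteq\tilde S$ we have the simply connected group $G_K$ with diagram $K$, and the localization of the system at $K$.

Define $N$ and $m$ by the folded weights. For each root $\mu$ of $N$ choose $D\in\Delta$ such that $\omega_{D,m(\mu)}$ is not orthogonal to $\supp\mu$. Choose an integral linear form on $V(\omega_{D,m(\mu)})$ of degree $\mu$ whose value on $e_\mu o$ is prime to $p$. Extend it to a form $\ell_\mu$ on $\bigotimes_iV(\omega_{D,i})$ by evaluating the other factors at $1$. The shifts of the $\ell_\mu$ define a slice for every $G_K$.

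Apply Proposition~\ref{Reduction} to these slices. For one $\sigma$ in each $F$-orbit of $\tilde\Sigma$ choose a Laurent monomial of total degree $\sigma$ in coordinates that have degrees in $\NN\sigma$ and are units on the tuple. Require this monomial and its shifts to have the value $1$. This determines the tuple for $G_K$ uniquely within its $T$-orbit. So the tuples are defined over $\ZZ_p$. They are compatible with the shift, and with restriction by Lemma~\ref{Local}. Their reductions form a shift-invariant family
\[
\tilde x=(\tilde x_E)_{E\in\tilde\Delta}
\]
over $\mathbb F_p$, and each $\tilde x|K$ is spherical with the localized system as its invariants. The \emph{folded tuple} $x$ is defined by
\begin{equation}\label{Folded}
x_D(g)=\tilde x_D(\tilde g),\qquad \tilde g=(F^ig)_i,\quad D\in\Delta.
\end{equation}
These are regular functions because only levels $i\ge0$ occur.

\begin{proposition}\label{Folding}
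The tuple $x$ is spherical, lies in a slice, and has the fold as its invariants. One has $\Gamma(x)\subseteq\ZZ[1/p]\Sigma$. For $J\subseteq S$, no non-trivial element of $(N\cap G_J)(k)$ fixes $x|J$.
\end{proposition}

\begin{proof}
The substitution \eqref{Folded} is a $G$-linear map $\bigotimes_iV(\omega_{D,i})^{(i)}\to V(\omega_D)$, where $(i)$ denotes the Frobenius twist. By \eqref{Socle} and induction the source has only one $U^-$-invariant line, so this map is injective. Hence the $\ell_\mu$ extend to forms that define a slice containing $x$. Moreover $\Gamma(x)$ consists of the folds of the non-zero degrees that occur in the $\tilde x_D$, $D\in\Delta$. This gives condition (a) of Lemma~\ref{Recog}. Condition (c) is clear.

Let $g\in G(k)$ with $gx\in\Aff$. Then $\tilde x_{F^iD}(\tilde g)=x_D(g)^{p^i}\ne0$ for all $i$ and $D$. There are unique $n_i\in N(k)$ such that $(n_i)^{-1}\tilde g\tilde x$ lies in the slices. Here $n_i$ is determined by the components of $\tilde g\tilde x$ whose degree is of level $i$. Therefore $n_{i+1}=Fn_i$. For any given color, \eqref{M} for sufficiently large $K$ gives
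\[
(n_i)^{-1}\tilde g\tilde x=\sum_\gamma\Big(\prod_{D\in\Delta}x_D(g)^{-\delta_D(\bar\gamma)}\Big)\tilde x_\gamma.
\]
By Lemma~\ref{FoldInj} there is $t\in T(k)$ such that the product equals $\bar\gamma(t)$ for all $\gamma$. So $gx=n_0tx$, and $x$ is admissible. If $g$ fixes $x$, then $\tilde g$ fixes $\tilde x$, and the same formula gives (b). Thus Lemma~\ref{Recog} applies.

If $n\in(N\cap G_J)(k)$ fixes $x|J$, then it fixes $\tilde x|(\{0\}\times J)$. So $n=1$ by Lemma~\ref{SliceLem}.
\end{proof}

\begin{proposition}\label{Unfolding}
The invariants of every spherical tuple are the fold of a periodic system with a cut.
\end{proposition}

\begin{proof}
\step{(i)} Call a spherical root $\beta+p^j\beta'$ with $j>0$ \emph{twisted}. By (A3) it forces $p^j\pair{\tau}{\beta}=\langle\tau,\beta'^\vee\rangle$ for all $\tau\in\Sigma$. For untwisted $\tau$ the pairings have absolute value $\le6$, so both vanish. In particular, roots of type $a$ or $2a$ are orthogonal to $\beta$ and $\beta'$.

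\step{(ii)} Let $\alpha$ be of type $a$ with colors $D,D'$. Suppose that $\sigma\in\Sigma$ is not a simple root moving $D$ or $D'$. The numbers $q_{D,\alpha}\delta_D(\sigma)$ and $q_{D',\alpha}\delta_{D'}(\sigma)$ are $\le0$, and their sum is $\pair{\sigma}{\alpha}$. We claim that they are integers.

We may assume $\pair{\sigma}{\alpha}\ne0$, so $\sigma$ is untwisted. Restrict to $J=\supp\sigma\cup\{\alpha\}$ and extract roots. If the weights are now restricted, then $\Lambda(x)$ contains a positive multiple of $\sigma$ with coefficients $\le7$, by Corollary~\ref{Small}. As $\sigma\in\Lambda(x)[1/p]$, we get $\sigma\in\Lambda(x)$, and the claim follows.

Otherwise two roots of $J$ move one color with different multiplicities. The support of $\sigma$ contains at most two white roots, and $\sigma$ pairs positively with one of them. By (i) and (A4), the two roots must therefore be $\alpha$ and a root $\beta\in\supp\sigma$ of type $a$, with $\alpha\notin\supp\sigma$. The list in the appendix gives $\pair{\sigma}{\beta}=0$; type $G_2$ is excluded because $\alpha$ is adjacent to $\supp\sigma$. Both colors of $\beta$ then vanish on $\sigma$. So one of our two numbers is $0$, and the claim follows again.

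\step{(iii)} Let $\tilde\sigma$ be $\sigma$ on level $0$ if $\sigma$ is untwisted, and $\beta+F^j\beta'$ if $\sigma=\beta+p^j\beta'$. Let $\tilde\Sigma$ consist of all shifts of the $\tilde\sigma$. Put $\tilde\Delta=\ZZ\times\Delta$. Write $q_{D,\alpha}=p^{j(D,\alpha)}$, and let $F^{i+j(D,\alpha)}\alpha$ move $F^iD$.

We define the Laurent polynomials $c_D=\sum_ic(F^iD,\tilde\sigma)F^i$ by choosing a root $\alpha$ that moves $D$. Put $a=\sum_i\langle\tilde\sigma,F^i\alpha^\vee\rangle F^i$ and $j=j(D,\alpha)$. In types $b$ and $2a$ let $c_D$ be $F^{-j}a$ and $F^{-j}a/2$, respectively. The latter is integral by (i) and because $\delta_D(\sigma)\in\ZZ[1/p]$. In type $a$, with second color $D'$, let
\[
c_D=\begin{cases}
F^{-j(D,\sigma)}&\text{if $\sigma\in S$ moves $D$},\\
F^{-j}\big(a-F^{j(D',\alpha)-j(D',\sigma)}\big)&\text{if $\sigma\in S$ moves $D'$ but not $D$},\\
F^{-j}q_{D,\alpha}\delta_D(\sigma)&\text{otherwise}.
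\end{cases}
\]
In all cases $c_D$ has integer coefficients in $[-6,2]$ and has the value $\delta_D(\sigma)$ at $p$. So it is independent of $\alpha$. The axioms of a spherical system hold by these formulas together with (A3) and (A4).
\end{proof}

%------------------------------------------------------------------
\section{Uniqueness of spherical tuples}\label{UNIQUE}

\begin{lemma}\label{TwoWhite}
If there are at most two white roots, then spherical tuples $x,x'$ with the same invariants are conjugate under $B$.
\end{lemma}

\begin{proof}
By admissibility it suffices to show conjugacy under $G$. We extract roots. As $\Sigma$ is linearly independent and orthogonal to the black roots, $|\Sigma|\le2$. If $\Sigma=\emptyset$, both tuples are conjugate to $o$ by Lemmas~\ref{SliceLem} and~\ref{Cone}.

\step{(i)} Let $\Sigma=\{\sigma\}$. By (A5) we may assume that the reduced identity components of $G_x$ and $G_{x'}$ coincide. Then $x_D$ and $x'_D$ are monomials in the equations of this group. If $\sigma$ is not a multiple of a simple root, these equations have linearly independent weights, so $x=x'$. If $\sigma$ is a multiple of $\alpha\in S$, a monomial is determined by its weight and by the multiplicities of its two zeros on $G_\alpha$. The normalizer exchanges the two zeros. So again $x$ and $x'$ are conjugate.

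From now on let $\Sigma=\{\sigma_1,\sigma_2\}$, and let $\alpha,\beta$ be the white roots. Their coroots are linearly independent on $\QQ\Sigma$. So they do not share a color of type $b$.

\step{(ii)} Suppose that they share a color $D$ of type $a$. Then $\Sigma=\{\alpha,\beta\}$, and we may assume $S=\Sigma$. The other two colors have the weights $\omega_\alpha$ and $\omega_\beta$. Move $x$ into a slice defined by these two components. As $\delta_D$ is positive on $\Sigma$, Lemma~\ref{Cone}(3) shows that they become $o_{\omega_\alpha}$ and $o_{\omega_\beta}$.

So the reduced identity component $H$ of $G_x$ lies in $TU^-$. It has dimension $\dim U$, and its character group has rank $1$ by (A3). Its unipotent radical $U'$ therefore has codimension one in $U^-$. The zero set of $x_D|U^-$ is a coset of $U'$. After conjugation by $U^-$ it is $U'$ itself, and then $H=T'U'$ with $T'\subseteq T$.

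Now $x_D|U^-$ is an additive polynomial in the simple root coordinates $s_\alpha,s_\beta$. It is an eigenvector of $T'$, with non-trivial character because $H$ has an open orbit. So it has the form $c_1s_\alpha^{q_1}+c_2s_\beta^{q_2}$. As both roots move $D$, we have $c_1c_2\ne0$. As $x_D$ is prime to $o_{\omega_\alpha}$ and $o_{\omega_\beta}$, we have $\omega_D=q_1\omega_\alpha+q_2\omega_\beta$. Finally $T$ acts transitively on the pairs $(c_1,c_2)$.

\step{(iii)} Suppose that no color is shared. Then the weights are restricted. Move both tuples into a slice defined by one color $D_\alpha$ of $\alpha$ and one color $D_\beta$ of $\beta$. The argument of (i) applies to $x^{\sigma_i}$ and $x'^{\sigma_i}$. After translating by $T$ we may therefore assume $x^{\sigma_i}=x'^{\sigma_i}$ for $i=1,2$.

Assume $x\ne x'$. Lemma~\ref{First} gives a primitive vector $v=x'_\gamma-x_\gamma$ with $\gamma$ in the interior of $\QQ_{\ge0}\Sigma$. We claim that $\alpha$ and $\beta$ are adjacent and that $\gamma=\alpha+\beta$.

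Say $\pair{\gamma}{\alpha}>0$, and change $v$ to $v'$ as in Lemma~\ref{Prim}(2). Both white roots occur in $\gamma$. Hence $e_{-\eta}v'=0$ for $\eta\ne\beta$, and $e_{-\beta}v'\in k^\times e_\mu o$, where $\mu=\gamma-\beta$ is a root with $\beta\notin\supp\mu$. Therefore
\begin{equation}\label{Commute}
e_{-\eta}e_\mu o=0\qquad\text{for all simple roots $\eta$ orthogonal to $\beta$}.
\end{equation}
By \eqref{Socle}, $\beta$ is adjacent to a root $\varepsilon\in\supp\mu$, which is unique. Let $\sigma_1$ be the spherical root for which the ratio of the coefficients of $\alpha$ and $\beta$ is greater than for $\gamma$. This ratio exceeds $1$. By the list in the appendix, $\beta$ can occur in $\sigma_1$ only in type $C_n$ with $\beta=\alpha_1$. But then $\mu=2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$, because $\mu$ is orthogonal to the black roots, and so $\gamma=\sigma_1$. Hence $\beta$ does not occur, and $\supp\sigma_1=\supp\mu$.

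If $\varepsilon$ is black, the list leaves three possibilities for $\supp\gamma$. We give the primitive vectors on the two rays.
\[
\begin{array}{llll}
&\beta&\sigma_1&\sigma_2\\
B_4&\alpha_1&\alpha_2+2\alpha_3+3\alpha_4&\alpha_1+\alpha_2+\alpha_3+\alpha_4\\
C_4&\alpha_4&\alpha_1+2\alpha_2+\alpha_3&\alpha_3+\alpha_4\\
E_6&\alpha_6&2\alpha_1+2\alpha_3+2\alpha_4+\alpha_2+\alpha_5&2\alpha_6+2\alpha_5+2\alpha_4+\alpha_2+\alpha_3
\end{array}
\]
In each case $\gamma\in\ZZ S$ is a combination of the two vectors with positive integer coefficients. Then the coefficient of $\alpha$ is too large for a root with support $\supp\sigma_1$.

So $\varepsilon=\alpha$. Then $\mu$ is orthogonal to the black roots, hence proportional to $\sigma_1$. If $\mu\ne\alpha$, then $\sigma_1$ is of type $B_n$ or $C_n$. In these cases $\mu-\eta$ is a root for some black $\eta$, contrary to \eqref{Commute}. This proves the claim.

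\step{(iv)} As $\gamma=\alpha+\beta$ is interior, $\alpha$ and $\beta$ are of type $a$ or $2a$. Rename them so that $\pair{\beta}{\alpha}=-1$. If $\alpha$ is of type $2a$, then $\delta_{D_\alpha}(\gamma)=1/2$, which contradicts Lemma~\ref{Cone}(2). So $\alpha$ has a second color $D'$. We may suppose that $D_\alpha$ was chosen with $\delta_{D_\alpha}(\beta)\le\delta_{D'}(\beta)$. Then $\delta_{D'}(\gamma)\ge1/2$. By Lemma~\ref{Cone}(3) the components of $v$ at $D_\alpha$ and $D_\beta$ vanish. Then so do those of every $e_{-\eta}v\in\Tc$, so $e_{-\eta}v=0$. This contradicts \eqref{Socle}.
\end{proof}

\begin{theorem}\label{Unique}
Every spherical tuple $x$ is conjugate under $B$ to the folded tuple $x'$ with the same invariants.
\end{theorem}

\begin{proof}
We work with groups of $k$-points. Put $H=G_x(k)$ and $H'=G_{x'}(k)$. Let $J$ run through the subsets of $S$ that consist of all black roots and at most two white roots.

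\step{(i)} By Lemmas~\ref{Local} and~\ref{TwoWhite} there are $b_J\in B\cap G_J$ with $b_J(x|J)=x'|J$. For $\sigma\in\Sigma\cap\ZZ J$ the value $\sigma(b_J)$ does not depend on the choice of $b_J$, because $\sigma\in\Lambda(x|J)[1/p]$. It does not depend on $J$ either, as one sees by restricting to the smallest possible $J$. After translating $x$ by $T$, all these values are $1$.

The torus part of $b_J$ then fixes $x'|J$. So there is $u_J\in N\cap G_J$ with $u_J(x|J)=x'|J$. It is unique by Proposition~\ref{Folding}. Hence the $u_J$ are compatible with the projections to smaller Levi subgroups.

\step{(ii)} Let $M_J$ be the group of $l\in L_J$ that fix $x|J$ and satisfy $\prod_{D\in\Delta}x_D(l)^{\delta_D(\sigma)}=1$ for all $\sigma\in\Sigma$. Define $M'_J$ in the same way for $x'$. Then $M'_J=u_JM_Ju_J^{-1}$, and $H\cap P_J$ projects into $M_J$.

The projection $H'\cap P_J\to M'_J$ is bijective. It is injective by Proposition~\ref{Folding}. Both groups have the same open orbit in $P_J/B$, so it remains to lift an element $tu\in M'_J\cap B$. Here all $\sigma(t)$ are $1$, so $t\in H'$. Write $ux'=nx'$ with $n\in N$. The image of $n$ in $L_J$ fixes $x'|J$, so it is trivial. Thus $n^{-1}u\in H'$ lifts $u$.

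We obtain compatible homomorphisms $\phi_J\colon H\cap P_J\to H'\cap P_J$.

\step{(iii)} Consider $G/B$ as the set of chambers of the building of $G$. Let $\Omega\subseteq G/B$ be open and dense. For $y\in\Omega$ let $\Omega_y$ be the set of chambers $z$ opposite to $y$ such that the apartment $A(y,z)$ lies in $\Omega$. This set is open and dense. Indeed, the chamber of $A(y,z)$ in a given position relative to $y$ depends algebraically on $z$ and runs through a Schubert cell. This cell meets $\Omega$ because its closure contains $y$.

So $\Omega$ is connected by galleries. Given a closed gallery $(y_i)$ in $\Omega$, choose $z\in\bigcap\Omega_{y_i}$. The minimal galleries from $y_i$ to $z$ lie in $\Omega$ and are related there by braid moves. Moreover, $y_i$ and $y_{i+1}$ have minimal galleries to $z$ that agree after the first step. Hence every closed gallery in $\Omega$ can be contracted in $\Omega$ by moves inside residues of rank $\le2$.

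Now let $y_0=B$ and $\Omega=Hy_0$. Galleries in $\Omega$ from $y_0$ correspond to words in the groups $H\cap P_\alpha$. So $H$ is the amalgam of the groups $H\cap P_I$ with $|I|\le2$. Hence the $\phi_J$ extend to a homomorphism $\phi\colon H\to H'$ of abstract groups.

\step{(iv)} Define $\psi\colon\Omega\to G/B$ by $\psi(hy_0)=\phi(h)y_0$. On $\Omega\cap P_J/B$ it is given by $u_J$. So $\psi$ maps panels injectively to panels of the same type. Hence it maps minimal galleries to minimal galleries of the same type. Such a gallery is determined by its type and its ends.

Choose $z\in\Omega_{y_0}$ and $u\in U$ with $uz=\psi(z)$. Then $\psi'=u^{-1}\psi$ fixes $A(y_0,z)$. On each panel of $y_0$ it is given by an element of $U$ with a second fixed point, so it is the identity there.

Let $z'\in\Omega_{y_0}$ be adjacent to $z$, and let $y'$ be the projection of $z'$ to the panel of $y_0$ opposite to the panel of $z$ and $z'$. There is a minimal gallery from $y'$ through $z'$ to $z$ inside $A(y_0,z')\cup\{z\}$. Its ends are fixed by $\psi'$, so $z'$ is fixed. As $\Omega_{y_0}$ is connected by (iii), $\psi'$ is the identity on $\Omega_{y_0}$.

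For $h\in H$ the elements $\phi(h)u$ and $uh$ thus agree on a dense open subset of $G/B$. So $uHu^{-1}\subseteq H'$. Both groups have codimension $\dim N+|\Sigma|$, so they have the same identity component. The components of $ux$ and of $x'$ are monomials in its equations, and they have the same restrictions to every $G_\alpha$. Hence $ux=x'$.
\end{proof}

%------------------------------------------------------------------
\section{Classification of spherically closed subgroups}\label{CLOSED}

It remains to decide which folded tuples $x$ are exact. We keep the notation of Section~\ref{FOLD}.

Let $\tilde J$ be the set of roots in $\tilde S$ that move no present color. For finite $K\subseteq\tilde S$ let $y$ be the part of $\tilde x|K$ indexed by the present colors. We write $\Aff_y$, $N_y$ and $\pr_y$ for the objects attached to the weights of $y$. The roots of $N_y$ are the $F^i\mu$ supported in $K$ with $i\ge m(\mu)$. So by our choice of the $\ell_\mu$, the tuple $y$ lies in a slice.

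Let $\Ac$ be the algebra of rational functions on the orbit of $\tilde x|K$ that is generated by the coordinates of $\pr_y$. It is the image of $\mathcal O(\Aff_y)^{N_y}$. So it is graded by $\NN K$, and it is a rational module for the Levi subgroup $L$ given by $\tilde J\cap K$.

\begin{lemma}\label{Dicho}
If $\varphi_\gamma\in\Ac$, then $\gamma\in C$ and $\bar\gamma\in\Lambda(x)$. Moreover, one of the following holds.
\begin{enumerate}
\item[(a)] The algebra $\Ac$ is spanned by functions $\varphi_\gamma$ with $\gamma\in C_0$. In this case $\Gamma(y)\subseteq C_0$, the tuple $y$ satisfies \eqref{M}, and $C\cap\NN K\subseteq\QQ_{\ge0}\Gamma(y)$.
\item[(b)] There is $\varphi_\gamma\in\Ac$ with $\gamma\notin C_0$ such that $\gamma$ is the degree of a primitive vector for the weights of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_\gamma\in\Ac$. Then $\gamma\in\NN\Gamma(y)\subseteq\NN\tilde\Sigma$. The function has no pole along an absent color moved by $K$, and colors not moved by $K$ are $\le0$ on $\gamma$ anyway. So $\gamma\in C$. Frobenius powers of the components, followed by restriction to $K$, define a morphism $Bx\to\Aff_y$. It pulls $\varphi_\gamma$ back to the function $bx\mapsto\bar\gamma(b)$. So $\bar\gamma\in\Lambda(x)$.

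Let $\Ac_0$ be the span of the $\varphi_\gamma\in\Ac$ with $\gamma\in C_0$. These functions are monomials in the present equations, so they are eigenfunctions of $L$. Let $Y$ be the closure of $G_Ky$. Then $Y\cap\Aff_y=N_y\times\operatorname{Spec}\Ac$.

Suppose $\Ac=\Ac_0$. Then $\Gamma(y)\subseteq C_0$, and $\pr_y$ is $U$-invariant on $Y\cap\Aff_y$. This gives \eqref{M}. Let $\gamma\in C\cap\NN K$. In the normalized orbit closure of $\tilde x|K$, the function $\varphi_\gamma$ is regular on the preimage of $\Aff_y$. By properness it is integral over $\mathcal O(Y\cap\Aff_y)$. Restricting to the torus orbit of $\tilde x|K$ gives $\gamma\in\QQ_{\ge0}\Gamma(y)$.

Otherwise choose a homogeneous $f\in\Ac\setminus\Ac_0$ whose degree $\gamma$ has minimal height. It is $U$-invariant modulo $\Ac_0$, so its weight $-\gamma$ is dominant for $L$. For $\alpha\in\tilde J\cap K$ and $n>0$ the weight $-\gamma+n\alpha$ is not orthogonal to $\alpha$, so it does not occur in $\Ac_0$. Hence $f$ is $U$-invariant. Thus $f$ is a multiple of $\varphi_\gamma$, and $\gamma\notin C_0$.

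Let $+$ denote the part of non-zero degree. An element of $U^-$ multiplies each $\varphi_\nu\in\Ac_0$ by a unit of $\mathcal O_{Y,o}$, because $\varphi_\nu$ is a monomial in the present equations. So the tangent space at $o$ of the zero scheme of $\Ac_0^+$ in $Y$ is $U^-$-stable. Its quotient by $\Tc$ is dual to $\Ac^+/((\Ac^+)^2+\Ac_0^+)$. This space is non-zero in degree $\gamma$ and zero in all smaller heights. So there is a primitive vector of degree $\gamma$.
\end{proof}

\begin{remark}
If $C\ne C_0$, the lemma gives an element of $C\setminus C_0$ with coefficients $\le7$. Elements of $C$ involve no negative level, and spherical roots of high level vanish on all absent colors. So one can decide by a finite computation whether a cut is distinguished.
\end{remark}

\begin{theorem}\label{Exact}
The folded tuple $x$ is exact if and only if the cut is distinguished. In this case $\Lambda(x)$ is generated by the $\bar\gamma$ with $\gamma\in C_0$.
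\end{theorem}

\begin{proof}
\step{(i)} Suppose that $x$ is exact and $C\ne C_0$. Choose $K$ minimal with $C\cap\NN K\not\subseteq C_0$. Then case (b) of Lemma~\ref{Dicho} holds. Write $\gamma=\eta+\mu$ as in Lemma~\ref{Prim}. We will show
\begin{equation}\label{Ten}
c(E,\gamma)\ge-10\qquad\text{for every absent color }E.
\end{equation}
As $p\ge11$, this implies that $\sum_{i<0}p^ic(F^iD,\gamma)$ lies strictly between $-1$ and $0$ for some $D\in\Delta$. Then $\delta_D(\bar\gamma)\notin\ZZ$. This contradicts exactness, because $\bar\gamma\in\Lambda(x)$.

Let $\beta$ move $E$. We have $\pair{\gamma}{\beta}\ge-6$. So we may assume that $\beta$ has a second color $D$ with $c(D,\gamma)>0$. Then $D$ is present. Let $M$ be the set of roots in $K$ that move $D$. Let $|\nu|$ be the sum of the coefficients of $\nu$ at $M$, and put $\theta(\nu)=\pair{\nu}{\beta}-|\nu|$. Since $c(D,\gamma)\le|\gamma|$, we have
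\[
c(E,\gamma)\ge\theta(\eta)+\theta(\mu).
\]

\emph{Case $|K|\le2$.} For a positive root $\nu$ supported in $K$ we have $\theta(\nu)\ge-\hgt(s_\beta\nu)\ge-5$, because $s_\beta\nu$ lies in a root system of rank $\le3$. This gives \eqref{Ten}.

\emph{Case $|M|=1$.} Clearly $\theta(\eta)\ge-4$. If $\beta\in M$, then $-\theta(\mu)$ is a coefficient of $s_\beta\mu$. If $\beta\notin M$, then $\beta\notin K$. In that case either $\beta$ is orthogonal to $\mu$, or $\mu$ is simple, or $|\mu|\le4$ and $\pair{\mu}{\beta}\ge-2$. So always $\theta(\mu)\ge-6$, which gives \eqref{Ten}.

\emph{Case $|K|\ge3$ and $|M|\ge2$.} For distinct $\varepsilon,\varepsilon'\in M$ the only color that is positive on $\varepsilon+\varepsilon'$ is $D$. So $\varepsilon+\varepsilon'$ lies in $C$, and hence in $C_0$ by the minimality of $K$. Thus
\[
0=c(E,\varepsilon+\varepsilon')=\pair{\varepsilon+\varepsilon'}{\beta}-2.
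\]
It follows that $M=\{\beta,\varepsilon\}$ with $\varepsilon$ orthogonal to $\beta$. The second color of $\varepsilon$ is absent, since otherwise $\varepsilon\in C_0$, whereas $c(E,\varepsilon)=-1$. No neighbor of $M$ lies in $\tilde J$, because $C_0$ is orthogonal to $\tilde J$.

Choose $\alpha\in K$ with $\pair{\gamma}{\alpha}>0$, and choose $\eta,\mu$ as in Lemma~\ref{Prim}(2). If $\alpha\notin M$, then $\supp\mu$ avoids $M$. If $\alpha\in M$, then $\supp\mu\subseteq\tilde J\cup M$, so $\mu$ is simple or its support avoids $M$. Hence $|\gamma|\le2$, and \eqref{Ten} follows.

\step{(ii)} From now on let $C=C_0$. Then case (a) of Lemma~\ref{Dicho} holds for every $K$. So $\Gamma(x)$ consists of folds of elements of $C_0$. By Lemma~\ref{Cone}, $\Lambda(x)$ lies in the group that these folds generate.

Conversely, the monoid $C_0\cap\NN K$ is free by (A2), and it spans the same cone as $\Gamma(y)$. Let $\gamma$ belong to its basis. By Corollary~\ref{Small} there is $n\le7$ with $n\gamma\in\Gamma(y)$. Then $\varphi_{n\gamma}\in\Ac$, so $n\bar\gamma\in\Lambda(x)$. Also $\bar\gamma\in\ZZ[1/p]\Sigma\subseteq\Lambda(x)[1/p]$. Hence $\bar\gamma\in\Lambda(x)$. This proves the last assertion. In particular, the forms $\delta_D$ are integral on $\Lambda(x)$.

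\step{(iii)} We claim that $U\cap G_x$ is defined in $U$ by the equations $\ell_\mu(ux)=0$, where $\mu$ runs through the roots of $N$. Let $u$ be a solution with values in some $k$-algebra, and put $\tilde u=(F^iu)_{i\ge0}$. The slice coordinates of $\tilde uy$ are powers of the $\ell_\mu(ux)$, so they vanish. Hence $\tilde uy=\pr_y(\tilde uy)=y$, because $\Ac$ consists of $U$-invariants. For large $K$ this means $ux=x$.

Let $x'$ be the tuple of equations of $G_x$, with associated data $o'$, $m'$ and $q'_{D,\alpha}\le q_{D,\alpha}$. Put $x(s)=\sum s^{\hgt\gamma}x_\gamma$, and define $x'(s)$ likewise. The equations $\ell_\mu(ux(s))=0$ define a subscheme of $U\times\Aff^1$. Its fiber at $s=0$ is $U\cap G_o$, whose codimension is the number of equations. So the subscheme is flat over $\Aff^1$ along this fiber. For $s\ne0$ it fixes $x'(s)$ by the claim. Therefore $U\cap G_o$ fixes $o'$, and so $m'(\alpha)=m(\alpha)$ for all $\alpha$.

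This gives $x'_D=x_D$ in types $b$ and $2a$. Let $\alpha$ be of type $a$ with colors $D_1,D_2$, and put $q_i=q_{D_i,\alpha}$ and $q'_i=q'_{D_i,\alpha}$. We know that $\min q'_i=\min q_i$. Let $q=\max q'_i$, and let $z_i$ be the position of the zero of $D_i$ on $G_\alpha$, considered as a function on $Bx$. The function $z_i^{q'_i}$ is a coordinate of the component $D_i$. So $(z_1-z_2)^q$ is a non-zero regular eigenfunction, and $q\alpha\in\Lambda(x)$. By (ii), $\delta_{D_i}(q\alpha)=q/q_i$ is an integer. So the maxima agree as well, and $q'_i=q_i$. Hence $x'=x$.
\end{proof}

%------------------------------------------------------------------
\section{Classification of spherical subgroups}

Let $G$ be reductive. Subgroups of $G$ are the same as subgroups of $G'\times Z$ that contain the kernel of $G'\times Z\to G$. So we work with $G'\times Z$, and we keep the letters $B$, $P_\alpha$ and $L_\alpha$.

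Let $H$ be spherical with $BH$ open. We normalize its equations to be invariant under $Z$. They form an exact tuple $x$ for $G'$, and $H\subseteq\bar H:=G'_x\times Z$. Each $\lambda\in\ZZ^\Delta\oplus X^*(Z)$ defines a monomial of weight $\omega(\lambda)$. Its restriction to $\bar H$ is a character $\chi_\lambda$. Let $\Lambda(H)$ be the group of those $\lambda$ for which $\chi_\lambda$ is trivial on $H$.

\begin{lemma}\label{RankOne}
Let $\alpha\in S$, and let $Q$ be the image of $H\cap P_\alpha$ in the group $\mathrm{PGL}_2$ of automorphisms of the line $B\backslash P_\alpha$.
\begin{enumerate}
\item[(1)] Let $z$ be a zero of $x_D$ on this line. Then the scheme-theoretic orbit $Q^0z$ has length $q_{D,\alpha}$, and it is an orbit of a unipotent subgroup of $Q$.
\item[(2)] The image of $H\cap U$ in $U_\alpha$ contains $U_{\alpha,m(\alpha)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced $B$-orbits in $P_\alpha/(H\cap P_\alpha)$ correspond to the scheme-theoretic $Q$-orbits on the line. This gives the length.

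If $\alpha$ is black, then $Q=\mathrm{PGL}_2$. Otherwise $Q$ contains a maximal torus or a maximal unipotent subgroup. Using (A6) in the second case, we find a maximal torus $T'$ that normalizes $Q^0$ and fixes the zeros. Near the identity, $Q$ is the product of its intersections with $T'$ and with the two root groups of $T'$ (\cite[2.1.12]{CGP}). This proves (1).

It also shows that $Q$ contains the $m(\alpha)$-th Frobenius kernels of both root groups. These generate the Frobenius kernel of $\mathrm{PGL}_2$, so $Q\supseteq U_{\alpha,m(\alpha)}$. The center of $L_\alpha$ is diagonalizable, and a subgroup of its product with $U_\alpha$ is a product of subgroups. So the image of $H\cap P_\alpha$ in $L_\alpha$ contains $U_{\alpha,m(\alpha)}$. This proves (2).
\end{proof}

\begin{proposition}\label{Generate}
The group $H$ is the common kernel in $\bar H$ of the characters $\chi_\lambda$, $\lambda\in\Lambda(H)$.
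\end{proposition}

\begin{proof}
Let $H'\supseteq H$ be this kernel. It suffices to show $H\cap B=H'\cap B$, since then the map of homogeneous spaces is birational. Both groups have the same image $A$ in the maximal torus, namely the common kernel of $\omega(\Lambda(H))$. So it suffices to show $H\cap U=\bar H\cap U$.

By Theorem~\ref{Unique} we may assume that $x$ is folded. Filter $U$ by the height of roots. Let $M_h\subseteq\bar M_h\subseteq\prod_{\hgt\mu=h}U_\mu$ be the graded pieces of $H\cap U$ and $\bar H\cap U$. If $u$ has filtration degree $h$ and coordinates $s_\mu$, then $\ell_\mu(ux)$ is a non-zero multiple of $s_\mu^{p^{m(\mu)}}$ for every root $\mu$ of $N$ of height $h$. Hence
\[
\bar M_h\subseteq\prod_{\hgt\mu=h}U_{\mu,m(\mu)}.
\]
We show that $M_h$ equals this product.

Suppose that this fails for $h=1$. Then a non-zero linear combination of the monomials $s_\alpha^{p^i}$ with $i<m(\alpha)$ vanishes on $M_1$. We may take it to be an eigenvector of $A$. The monomials have distinct weights under $A$. Indeed, $\alpha^\vee$ is divisible by $p^{m(\alpha)}$ on $\omega(\Lambda(H))$. So $p^i\alpha-p^j\beta\in\omega(\Lambda(H))$ with $i\le j$ implies $2\equiv p^{j-i}\pair{\beta}{\alpha}\pmod p$, which forces $(\alpha,i)=(\beta,j)$. So a single monomial vanishes on $M_1$. This contradicts Lemma~\ref{RankOne}(2).

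For $h>1$ write $\mu=\alpha+\nu$ with $\alpha$ simple and $\nu$ a root. The commutator induces a non-zero bilinear map $U_\alpha\times U_\nu\to U_\mu$. The image of $U_{\alpha,m(\alpha)}\times U_{\nu,m(\nu)}$ generates $U_{\mu,m(\mu)}$. We conclude by induction.
\end{proof}

\begin{theorem}\label{Main}
Attach to a spherical subgroup scheme $H$ of $G$ the periodic system and the cut whose fold gives the invariants of its equations, together with the lattice $\Lambda(H)$. This yields a bijection from the set of conjugacy classes of spherical subgroup schemes to the set of isomorphism classes of spherical data for $G$.
\end{theorem}

\begin{proof}
The periodic system and the cut exist and are unique by Proposition~\ref{Unfolding} and Lemma~\ref{FoldInj}. By Theorems~\ref{Unique} and~\ref{Exact} the cut is distinguished, and $\chi_\lambda$ is trivial on $\bar H$ exactly for $\lambda\in\Xi$. The map $\omega$ identifies $\Lambda(H)$ with the weight lattice of $G/H$. Condition (b) of Definition~\ref{Datum} holds by (A3). So we obtain a spherical datum. It determines $H$ up to conjugacy by Theorem~\ref{Unique} and Proposition~\ref{Generate}.

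Conversely, let a spherical datum be given. Its folded tuple $x$ is exact. Let $H\subseteq\bar H=G'_x\times Z$ be the common kernel of the $\chi_\lambda$, $\lambda\in\Lambda$. Then $\bar H/H$ is diagonalizable with character group $\Lambda/\Xi$.

On $B\cap\bar H$ the character $\chi_\lambda$ is inverse to $\omega(\lambda)$. So it is trivial there if and only if $\omega(\lambda)\in\omega(\Xi)$. By condition (a), $B\cap\bar H$ therefore maps onto $\bar H/H$. Hence $H$ is spherical with weight lattice $\omega(\Lambda)$. It contains the kernel of $G'\times Z\to G$ because $\omega(\Lambda)\subseteq X^*(T)$.

It remains to show that $x$ is the tuple of equations of $H$. For $\alpha\in S$ let $Q\subseteq\bar Q$ be the groups of Lemma~\ref{RankOne} for $H$ and $\bar H$. The quotient $\bar Q/Q$ is diagonalizable, so both groups have the same unipotent subgroups. Hence the zeros and their multiplicities are the same. The type of $\alpha$ could only change from $2a$ to $a$, and this is excluded by condition (b). So $\bar H(k)$ fixes every color of $H$, and the two groups have the same equations.
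\end{proof}

Together with \cite{Kn1}, the theorem classifies the spherical $G$-varieties over $k$ by spherical data and strictly convex colored fans. Formula \eqref{Folded} also gives:

\begin{corollary}\label{Steinberg}
Every spherical subgroup scheme of $G$ is conjugate to one that is defined over $\mathbb F_p$ and has equations of the form $g\mapsto\tilde x_D(g,Fg,\dots,F^ng)$. Here the $\tilde x_D$ are reductions of equations of colors of a spherical subgroup of $(G')^{n+1}$ in characteristic $0$.
\end{corollary}

%------------------------------------------------------------------
\section{Spherical subgroups in characteristic $5$ and $7$}\label{SMALL}

\begin{proposition}\label{Witt}
Let $G$ be simply connected of type $B_2$ with $p=5$, or of type $G_2$ with $p=7$. Then $G$ has a spherical subgroup scheme whose cut is not distinguished.
\end{proposition}

\begin{proof}
Let $S=\{\alpha,\beta\}$, and grade $\mathfrak g=\Lie G$ by height. Let $(e,2\rho^\vee,f)$ be a principal triple with $e\in\mathfrak g_1$ and $f\in\mathfrak g_{-1}$. Let $U'\subseteq U^-$ be the preimage of the line $kf$ in $U^-/[U^-,U^-]$, and put $H_0=(2\rho^\vee)(\mathbb G_m)\,U'$. This group has an open orbit in the big cell $U^-$ of $B\backslash G$. Its colors are the two boundary divisors $E_\alpha,E_\beta$ and the closure $D$ of $U'$, which is moved by both roots.

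For the normalized invariant form, $(e,f)$ is the Dynkin index of the triple, which is $10$ or $28$. So it vanishes in $k$. Hence $kf$ is the orthogonal of $e$ in $\mathfrak g_{-1}$, and this contains $[e,\mathfrak g_{-2}]$. Also $e^{[p]}=0$. Therefore
\[
\mathfrak w=ke\oplus\Lie H_0
\]
is an $H_0$-stable restricted subalgebra. It is the known Witt subalgebra of $\mathfrak g$ (\cite{HS1}, \cite{HS2}).

Let $H$ be the product of $H_0$ and the subgroup of height one with Lie algebra $\mathfrak w$. As $e\in\Lie B$, we have $H=(H\cap B)H_0$. So the orbit of the base point in $B\backslash G$ is still the reduced divisor $U'$. On the other hand $e$ stabilizes neither $ko_{\omega_\alpha}$ nor $ko_{\omega_\beta}$, while $H$ stabilizes the lines spanned by the $p$-th powers. So the cut of $H$ is $\{D,FE_\alpha,FE_\beta\}$. Finally
\[
c(E_\alpha,\alpha+\beta)=\pair{\beta}{\alpha}<0,\qquad c(E_\beta,\alpha+\beta)=\pair{\alpha}{\beta}<0.
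\]
Hence $\alpha+\beta\in C\setminus C_0$.
\end{proof}

%------------------------------------------------------------------
\appendix
\section{Reminder on spherical systems}

We use only spherically closed systems (\cite{Lu}, \cite[Chapter~1]{BL}, \cite[\S1]{BP}). Let $S^p\subseteq S$ be a set of black roots. An element $\sigma\in\NN S$ is \emph{compatible} with $S^p$ if it is orthogonal to $S^p$ and appears in the following list.
\[
\begin{array}{lll}
\text{support}&\sigma&\text{white roots in the support}\\\hline
A_1&\alpha_1,\ 2\alpha_1&\alpha_1\\
A_1\times A_1&\alpha_1+\alpha'_1&\alpha_1,\alpha'_1\\
A_n,\ B_n\ (n\ge2),\ G_2&\alpha_1+\dots+\alpha_n&\alpha_1,\alpha_n\\
B_n\ (n\ge2)&2\alpha_1+\dots+2\alpha_n&\alpha_1\\
B_3&\alpha_1+2\alpha_2+3\alpha_3&\alpha_3\\
C_n\ (n\ge3)&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n&\alpha_2,\text{ possibly }\alpha_1\\
D_n\ (n\ge3)&2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n&\alpha_1\\
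F_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&\alpha_4\\
G_2&4\alpha_1+2\alpha_2&\alpha_1
\end{array}
\]
A \emph{spherical system} consists of $S^p$, a linearly independent set $\Sigma$ of compatible elements, a set $\Delta$ of colors, each moved by some white root, and linear forms $c(D,\cdot)\colon\ZZ\Sigma\to\ZZ$. The axioms are as follows.
\begin{itemize}
\item A root $\alpha\in S\cap\Sigma$ (type $a$) moves two colors, and their forms add up to $\alpha^\vee$. For such a color, $c(D,\sigma)=1$ if $\sigma$ is a simple root moving $D$, and $c(D,\sigma)\le0$ for all other $\sigma\in\Sigma$.
\item A root with $2\alpha\in\Sigma$ (type $2a$) moves one color. Its form is $\alpha^\vee/2$, and it is $\le0$ on $\Sigma\setminus\{2\alpha\}$.
\item Any other white root (type $b$) moves one color, with form $\alpha^\vee$.
\item Distinct roots $\alpha,\beta$ that are not both of type $a$ share a color if and only if they are orthogonal and $\alpha+\beta\in\Sigma$.
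\end{itemize}
The \emph{weight} of $D$ is the sum of the $\omega_\alpha$ for $\alpha$ moving $D$, doubled in type $2a$. The \emph{localization} at $K\subseteq S$ retains the spherical roots supported in $K$ and the colors moved by $K$.

\medskip
\noindent(A1) Over $\mathbb C\cong\overline\QQ_p$, spherically closed subgroups are classified by spherical systems, and their weight lattice is $\ZZ\Sigma$ (\cite{Lo}, \cite{BP}, \cite{CF}). Every isomorphism of systems is induced by a conjugation (Losev, see \cite[Appendix~B]{Bo}).

\medskip
\noindent(A2) A set $\Delta'$ of colors is distinguished if a combination of its forms with positive coefficients is $\ge0$ on $\Sigma$. By linear duality this means that every $\gamma\in\NN\Sigma$ with $c(\Delta',\gamma)\le0$ has $c(\Delta',\gamma)=0$. The monoid of these $\gamma$ is then free (\cite[Theorem~3.1]{Br}).

\medskip
Now let $H$ be a spherical subgroup scheme in characteristic $p>3$, with weight lattice $\Lambda$. Statements (A3) and (A4) also hold in characteristic $0$ if one reads $p=1$.

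\medskip
\noindent(A3) (\cite[\S2, \S5, Proposition~6.5]{Kn4}, \cite[\S4]{Kn5}.) Each white root has type $a$, $2a$ or $b$, and moves two, one or one colors, respectively. The first two cases occur exactly if $\alpha\in\Sigma$ or $2\alpha\in\Sigma$. If $\alpha$ moves $D$, then $\pair{\omega_D}{\alpha}$ is a power $q_{D,\alpha}$ of $p$, or twice such a power in type $2a$. In type $2a$ one has $\alpha\notin\Lambda[1/p]$.

For $D$ of type $a$ one has $\delta_D(\sigma)=1/q_{D,\sigma}$ if $\sigma$ is a simple root moving $D$, and $\delta_D(\sigma)\le0$ for all other $\sigma\in\Sigma$. Two roots share at most one color, and then both are of type $a$ or both are of type $b$. Roots $\alpha,\beta$ of type $b$ share a color $D$ if and only if they are orthogonal and a positive combination of them lies in $\Sigma$. This combination is proportional to $q_{D,\alpha}\alpha+q_{D,\beta}\beta$.

For semisimple $G$ the number of colors is $\operatorname{rk}\Lambda+\operatorname{rk}X^*(H)$. The groups $U$ and $N$ have the same orbits in the open $B$-orbit (\cite[1.2]{Kn2}).

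\medskip
\noindent(A4) (\cite[\S2, \S4, \S7]{Kn5}.) The valuation cone is defined by the inequalities $\sigma\le0$ for $\sigma\in\Sigma$. The set $\Sigma$ is linearly independent, and its elements are pairwise obtuse for every invariant scalar product. Each $\sigma$ is compatible with $S^p$, or has the form $\alpha+p^j\beta$ with orthogonal white roots $\alpha,\beta$ that are orthogonal to $S^p$. Here we double Knop's roots of type $B_n$ or $G_2$ where the list above requires it. One has $\Sigma\subseteq\Lambda[1/p]$.

\medskip
\noindent(A5) (\cite[\S2, \S7]{Kn5}.) A reduced connected $H$ with $\operatorname{rk}\Lambda=1$ and $\Sigma=\{\sigma\}$ is determined up to conjugacy by $S^p$ and $\QQ\sigma$. If $\sigma$ is a multiple of a simple root, $H$ is parabolically induced from a maximal torus of $\mathrm{PGL}_2$.

\medskip
\noindent(A6) For a subgroup scheme $P\supseteq TU^-$ and $\mu>0$ write $P\cap U_\mu=U_{\mu,m(\mu)}$. Then $m(\mu)$ is the minimum of $m$ on $\supp\mu$ (\cite{Wen}). Every subgroup scheme containing $U^-$ is normalized by $T$ (\cite{MT}).

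\begin{thebibliography}{CGP}
\bibitem[AB]{AB} V.~Alexeev, M.~Brion, \emph{Moduli of affine schemes with reductive group action}, J. Algebraic Geom. 14 (2005).
\bibitem[ACF]{ACF} R.~Avdeev, S.~Cupit-Foutou, \emph{New and old results on spherical varieties via moduli theory}, Adv. Math. 328 (2018).
\bibitem[Bo]{Bo} M.~Borovoi, with an appendix by G.~Gagliardi, \emph{Equivariant models of spherical varieties}, arXiv:1710.02471.
\bibitem[Br]{Br} P.~Bravi, \emph{Primitive spherical systems}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[BL]{BL} P.~Bravi, D.~Luna, \emph{An introduction to wonderful varieties with many examples of type $F_4$}, J. Algebra 329 (2011).
\bibitem[BP]{BP} P.~Bravi, G.~Pezzini, \emph{Primitive wonderful varieties}, Math. Z. 282 (2016).
\bibitem[BLV]{BLV} M.~Brion, D.~Luna, Th.~Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).
\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber, G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
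\bibitem[CF]{CF} S.~Cupit-Foutou, \emph{Wonderful varieties: a geometrical realization}, arXiv:0907.2852.
\bibitem[DM]{DM} A.~Devillers, B.~M\"uhlherr, \emph{On the simple connectedness of certain subsets of buildings}, Forum Math. 19 (2007).
\bibitem[HS1]{HS1} S.~Herpel, D.~Stewart, \emph{On the smoothness of normalisers and the subalgebra structure of modular Lie algebras}, arXiv:1402.6280.
\bibitem[HS2]{HS2} S.~Herpel, D.~Stewart, \emph{Maximal subalgebras of Cartan type in the exceptional Lie algebras}, arXiv:1409.3861.
\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[Kn1]{Kn1} F.~Knop, \emph{The Luna--Vust theory of spherical embeddings}, Proc. Hyderabad Conf. on Algebraic Groups, 1991.
\bibitem[Kn2]{Kn2} F.~Knop, \emph{\"Uber Bewertungen, welche unter einer reduktiven Gruppe invariant sind}, Math. Ann. 295 (1993).
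\bibitem[Kn3]{Kn3} F.~Knop, \emph{Homogeneous varieties for semisimple groups of rank one}, Compositio Math. 98 (1995).
\bibitem[Kn4]{Kn4} F.~Knop, \emph{Localization of spherical varieties}, Algebra Number Theory 8 (2014).
\bibitem[Kn5]{Kn5} F.~Knop, \emph{Spherical roots of spherical varieties}, Ann. Inst. Fourier 64 (2014).
\bibitem[KR1]{KR1} F.~Knop, G.~R\"ohrle, \emph{Spherical subgroups in simple algebraic groups}, Compos. Math. 151 (2015).
\bibitem[KR2]{KR2} F.~Knop, G.~R\"ohrle, \emph{Spherical subgroups in reductive algebraic groups}, arXiv:2607.03864.
\bibitem[Lo]{Lo} I.~Losev, \emph{Uniqueness property for spherical homogeneous spaces}, Duke Math. J. 147 (2009).
\bibitem[Lu]{Lu} D.~Luna, \emph{Vari\'et\'es sph\'eriques de type $A$}, Publ. Math. IH\'ES 94 (2001).
\bibitem[MT]{MT} M.~Maccan, R.~Terpereau, \emph{Horospherical subgroups in positive characteristic}, arXiv:2509.15003.
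\bibitem[Ti1]{Ti1} J.~Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. 386, 1974.
\bibitem[Ti2]{Ti2} J.~Tits, \emph{Ensembles ordonn\'es, immeubles et sommes amalgam\'ees}, Bull. Soc. Math. Belg. S\'er. A 38 (1986).
\bibitem[Wed]{Wed} T.~Wedhorn, \emph{Spherical spaces}, arXiv:1512.01972.
\bibitem[Wen]{Wen} C.~Wenzel, \emph{Classification of all parabolic subgroup-schemes of a reductive linear algebraic group over an algebraically closed field}, Trans. Amer. Math. Soc. 337 (1993).
\end{thebibliography}

\end{document}
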